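\documentclass[12pt]{amsart}

\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage{esint}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\renewcommand{\div}{\operatorname{div}}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb R}
\newcommand{\Bu}{\boldsymbol{u}}
\newcommand{\Bv}{\boldsymbol{v}}
\newcommand{\Bw}{\boldsymbol{w}}
\newcommand{\Bz}{\boldsymbol{z}}
\newcommand{\Bb}{\boldsymbol{b}}
\newcommand{\Be}{\boldsymbol{e}}
\newcommand{\Bf}{\boldsymbol{f}}
\newcommand{\HL}{\mathsf M}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\loc}{\mathrm{loc}}

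\begin{document}

\title[Steady flows with large scale-critical forces]
{Steady Navier-Stokes flows with large scale-critical forces in dimensions four and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Navier-Stokes equations, self-similar solutions, large external forces, critical spaces, existence, uniqueness}
\subjclass[2020]{35Q30, 35C06, 35B45, 35A01, 76D05}

\begin{abstract}
We prove that the steady Navier-Stokes equations in $\R^n$, $n\geq4$, have a solution in $L^{n,\infty}$ for every force in $L^{n/3,\infty}$, with no assumption of smallness or symmetry. If the force is self-similar or discretely self-similar, the solution can be chosen with the same symmetry. This extends the existence theorem of Gui, Liu, Wang, and Xie and of Ma, which treats $(-3)$-homogeneous, locally Lipschitz forces. Every solution in $L^{n,\infty}$ is bounded pointwise by a multiple of the cube root of the maximal function of the force. In particular, any force bounded by $A|x|^{-3}$ drives a flow bounded by $C|x|^{-1}$. Homogeneity is replaced in the proof by the choice of a ball on which an almost monotone quantity nearly attains its supremum.
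\end{abstract}

\maketitle

\section{Introduction and main results}

This paper concerns the steady Navier-Stokes system
\begin{equation}\label{NS}
-\Delta\Bu+(\Bu\cdot\nabla)\Bu+\nabla p=\Bf,\quad \div\Bu=0\qquad\text{in }\R^n
\end{equation}
for a velocity $\Bu$ and a pressure $p$ driven by a given force $\Bf$. By a solution we mean a divergence-free field $\Bu\in L^2_\loc(\R^n)$ that satisfies \eqref{NS} in distributions for some $p$, with the nonlinear term read as $\div(\Bu\otimes\Bu)$. A general reference is \cite{Galdi}.

\subsection{Finite energy solutions}
Leray's method \cite{Leray} produces weak solutions in all dimensions, and for $n=4$ they are regular when the force is \cite{Gerhardt}. For $n\geq5$ the energy is supercritical, and regular solutions have been constructed by means of the total head pressure, starting with Frehse and R\r{u}\v{z}i\v{c}ka \cite{FR94,FR95} and Struwe \cite{Struwe}. Bounded, compactly supported forces on $\R^n$ were treated by Li and Yang \cite{LY} for $5\leq n\leq15$. Wang and Yang \cite{WY} treated $n\geq16$ and also allowed $\Bf\in L^\infty\cap L^{2n/(n+2)}$.

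\subsection{Existence and uniqueness for scale-critical forces}
The system \eqref{NS} is preserved by the maps
\begin{equation}\label{scaling}
\Bu\mapsto\lambda\Bu(\lambda\,\cdot),\quad p\mapsto\lambda^2p(\lambda\,\cdot),\quad \Bf\mapsto\lambda^3\Bf(\lambda\,\cdot),\qquad\lambda>0.
\end{equation}
A velocity or a force is self-similar if it is fixed by all of these maps, and discretely self-similar with factor $\lambda>1$ if it is fixed by the map with that $\lambda$. The norms of $L^{n,\infty}$ for $\Bu$ and of $L^{n/3,\infty}$ for $\Bf$ are invariant under \eqref{scaling}, and they allow the profiles $|x|^{-1}$ and $|x|^{-3}$.

For $\Bf=0$ and $n\geq4$, self-similar solutions that are smooth away from the origin vanish \cite{Sverak}. So do smooth solutions with $|\Bu|\leq C|x|^{-1}$ \cite{BGLWXrigid}; see also \cite{GLWXtrans}. Chen, Wang, Wang, Yang, and Yu \cite{CWWYY} proved rigidity theorems under scale-invariant integral bounds in dimensions four and five.

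Small forces in critical spaces can be handled by contraction \cite{KY,PP,KKS}. For large forces of critical size, the existence results known to us assume exact self-similarity. Shi \cite{Shi} treated self-similar forces in $L^{4/3,\infty}(\R^4)$. Bang, Gui, Liu, Wang, and Xie \cite{BGLWX} treated self-similar forces that are Lipschitz on $S^{n-1}$, for $4\leq n\leq16$. The bound $n\leq16$ was removed by Gui, Liu, Wang, and Xie \cite{GLWX} and independently by Ma \cite{Ma}. These proofs reduce \eqref{NS} to the sphere, so they do not apply even to smooth discretely self-similar forces.

We remove both the self-similarity and the Lipschitz condition. Let $\HL$ be the centered Hardy-Littlewood maximal operator. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $n\geq4$ and $\|\Bf\|_{L^{n/3,\infty}(\R^n)}\leq N<\infty$.
\begin{itemize}
\item[(i)] The system \eqref{NS} has a solution $\Bu\in L^{n,\infty}(\R^n)$. If $\Bf$ is self-similar, or discretely self-similar with factor $\lambda$, then $\Bu$ can be chosen with the same property.
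\item[(ii)] Every solution $\Bu\in L^{n,\infty}(\R^n)$ satisfies
\begin{equation}\label{pointwise}
|\Bu(x)|\leq C\,(\HL\Bf(x))^{1/3}\quad\text{for a.e. }x\in\R^n
\end{equation}
and, with the pressure suitably normalized,
\begin{equation}\label{norms}
\|\Bu\|_{L^{n,\infty}}+\|\nabla\Bu\|_{L^{n/2,\infty}}+\|p\|_{L^{n/2,\infty}}+\|\nabla^2\Bu\|_{L^{n/3,\infty}}\leq C,
\end{equation}
where $C=C(n,N)$. In particular, $|\Bf|\leq A|x|^{-3}$ implies $|\Bu|\leq C(n,A)|x|^{-1}$.
\item[(iii)] Let $0<\alpha<1$. On any open set where $\Bf$ is locally $C^\alpha$, every such solution is locally $C^{2,\alpha}$. It is smooth on any open set where $\Bf$ is smooth.
\item[(iv)] There is $\epsilon(n)>0$ such that, if $N\leq\epsilon(n)$, the solution is unique in all of $L^{n,\infty}(\R^n)$.
\end{itemize}
\end{theorem}

For $n\geq5$ the proof covers a larger class of forces. For $1\leq s<\infty$ and $a>0$, define the Morrey space $\cM^{s,a}$ by the norm
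\[
[g]_{s,a}:=\sup_{y\in\R^n,\ \rho>0}\rho^a\Big(\fint_{B_\rho(y)}|g|^s\,dx\Big)^{1/s}.
\]
It contains $L^{n/a,\infty}$ when $s<n/a$. Put
\[
q_5=\frac{48}{29},\qquad q_6=\frac{15}8,\qquad q_n=\frac{3n}{10}\quad(n\geq7),
\]
and note that $\frac43<q_n<\frac n3$.

\begin{theorem}\label{thm:morrey}
Let $n\geq5$, $q_n<q<n/3$, and $[\Bf]_{q,3}\leq N<\infty$. Then assertions (i), (iii), (iv) of Theorem \ref{thm:main} and the estimate \eqref{pointwise} hold with $\cM^{4,1}$ in place of $L^{n,\infty}$. The constants may also depend on $q$.
\end{theorem}

\begin{remark}
Theorem \ref{thm:main} contains \cite[Theorem 1.1]{GLWX}. The $C^{2,\alpha}$ bound stated there follows from (ii) and interior estimates. For uniqueness, note that a classical self-similar solution on $\R^n\setminus\{0\}$ lies in $L^{n,\infty}$ and solves \eqref{NS} across the origin. Indeed, with a homogeneous pressure, the residual is supported at $0$ and is homogeneous of degree $-3>-n$, so it vanishes.

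For self-similar forces, the hypothesis of Theorem \ref{thm:main} is just $\Bf\in L^{n/3}(S^{n-1})$. If $n\geq11$, Theorem \ref{thm:morrey} applies with $q=(n-1)/3$ to every self-similar $\Bf\in L^{(n-1)/3}(S^{n-1})$. This is the critical exponent on the sphere.
\end{remark}

\begin{remark}
The restriction $n\geq4$ is sharp; compare \cite{Shi}. Let $\Bf$ be smooth and self-similar on $\R^3\setminus\{0\}$, with $\Be:=\int_{S^2}\Bf\,d\sigma\neq0$. Take a divergence-free $\boldsymbol\varphi\in C_c^\infty(B_2)$ equal to $\Be$ on $B_1$, and test \eqref{NS} with $\boldsymbol\varphi(x/R)-\boldsymbol\varphi(x)$. The force gives $|\Be|^2\log R+O(1)$ as $R\to\infty$, whereas the other terms stay bounded if $|\Bu|\leq C|x|^{-1}$. Hence there is no solution on $\R^3\setminus\{0\}$ with this bound.
\end{remark}

\begin{remark}
The constant in \eqref{pointwise} is obtained by compactness and is not explicit. We do not know whether Theorem \ref{thm:morrey} holds for smaller $q$, or whether existence holds for all $\Bf=\div F$ with $F\in L^{n/2,\infty}$.
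\end{remark}

\subsection{Main ideas of the proof}
The main task is an a priori bound in a scale-invariant norm. Let $n\geq5$, let $H=\frac12|\Bu|^2+p$ be the total head pressure, write $H_\pm=\max\{\pm H,0\}$, and set
\begin{equation}\label{defKH}
K:=[\Bu]_{2,1},\qquad \cH:=[H_+]_{2,2}.
\end{equation}
Up to harmless terms, we prove the two inequalities
\begin{equation}\label{two}
\cH\leq CNK^{\theta}\quad\text{for some }\theta<\tfrac43,\qquad\qquad K\leq C\cH^{3/4}.
\end{equation}
Together they bound $K$. The scheme of playing two such estimates against each other comes from \cite{BGLWX,GLWX}, but the proofs there use homogeneity for both.

For the first inequality we use duality and study the level sets of a solution of the adjoint drift equation. As in \cite{WY}, truncation estimates do not see a divergence-free drift, and they control the capacity of these sets. A heat kernel bound controls their diameter.

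The second inequality is the main new step. The weighted pressure identity of \cite{FR94}, whose endpoint form is used in \cite{WY,GLWX}, yields a quantity $P(y,\rho)$ that increases in $\rho$ up to an error governed by $H_+$. A radial monotonicity identity also underlies the rigidity results of \cite{CWWYY}. We choose a ball on which $P$ is almost maximal among all balls. On the surrounding annulus $P$ has little room to increase. This bounds the radial velocity and $H_-$, just as the spherical identity of \cite{BGLWX} does for self-similar flows. A convex function of $H$ with square-root growth at $-\infty$ then bounds the vorticity in $L^{4/3}$, and an interpolation inequality recovers $K$.

For $n=4$ we apply the same extremal choice to the energy flux between Littlewood-Paley shells. For this flux see \cite{CCFS}; the argument is related to the Saint-Venant estimates of \cite{LS}. In all dimensions, the a priori bound and compactness give \eqref{pointwise}, and degree theory gives existence.

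\subsection{Organization of the paper}
Section \ref{sec:head} collects the tools and estimates the total head pressure. Section \ref{sec:apriori} proves the a priori bound for the velocity. Section \ref{sec:proof} derives \eqref{pointwise} and completes the proofs of both theorems.

\section{Preliminaries and estimates for the total head pressure}\label{sec:head}

To treat the two theorems together, we fix $q\in(q_n,n/3)$ when $n\geq5$ and write
\[
(\cF,\cU):=\begin{cases}(L^{4/3,\infty},\,L^{4,\infty}),&n=4,\\ (\cM^{q,3},\,\cM^{4,1}),&n\geq5.\end{cases}
\]
In either case $L^{n/3,\infty}\subset\cF\subset\cM^{1,3}$ and $L^{n,\infty}\subset\cU\subset\cM^{2,1}$. From now on $\|\Bf\|_\cF\leq N$. Unless indicated otherwise, constants depend only on $n$ and on fixed exponents. Repeated Cartesian indices are summed.

\subsection{Potential estimates and local energy estimates}
Let $I_\nu g=|x|^{\nu-n}*g$. We use the H\"older and Young inequalities in Lorentz spaces \cite{ONeil} and the following facts.

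\begin{itemize}
\item[(a)] Let $a>0$ and $1<s<n/a$. The operator $\HL$ and the classical Calder\'on-Zygmund operators are bounded on $\cM^{s,a}$ and on $L^{n/a,\infty}$. For $0<\nu<a$, the operator $I_\nu$ is bounded from $\cM^{s,a}$ to $\cM^{sa/(a-\nu),\,a-\nu}$ and from $L^{n/a,\infty}$ to $L^{n/(a-\nu),\infty}$. See \cite{Adams,CF,ONeil}.
\item[(b)] The Fefferman-Phong inequality \cite{Fefferman}: if $2<s\leq n$ and $\phi\in H^1(\R^n)$, then
\begin{equation}\label{FP}
\int|\Bv|^2\phi^2\,dx\leq C[\Bv]_{s,1}^2\int|\nabla\phi|^2\,dx.
\end{equation}
\item[(c)] The Coifman-Rochberg inequality \cite{CR}: if $\HL g<\infty$ a.e., then
\begin{equation}\label{CR}
\HL\big((\HL g)^{2/3}\big)\leq C(\HL g)^{2/3}\quad\text{a.e.}
\end{equation}
\item[(d)] Two inequalities of Hedberg type \cite{Hedberg}: for $\Bv\in W^{1,1}_\loc$ and $g\in L^1_\loc$,
\begin{equation}\label{Hedberg}
|\Bv|^2\leq C[\Bv]_{2,1}\HL(\nabla\Bv),\qquad I_2|g|\leq C[g]_{1,3}^{2/3}(\HL g)^{1/3}\quad\text{a.e.}
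\end{equation}
They follow by optimizing in $\rho>0$ the bounds $|\Bv|\leq C\rho\,\HL(\nabla\Bv)+\rho^{-1}[\Bv]_{2,1}$ and $I_2|g|\leq C\rho^2\HL g+C\rho^{-1}[g]_{1,3}$.
\end{itemize}

Let $\cS$ denote convolution with the Stokes fundamental tensor. Put $\cB(\Bu,\Bv)=-\cS\div(\Bu\otimes\Bv)$, with the derivative placed on the kernel. Then
\begin{equation}\label{kernel}
|\cS\Bf|\leq CI_2|\Bf|,\qquad|\cB(\Bu,\Bv)|\leq CI_1(|\Bu||\Bv|).
\end{equation}
By (a), the maps $\cS:\cF\to\cU$ and $\cB:\cU\times\cU\to\cU$ are bounded.

\begin{lemma}[Representation]\label{lem:rep}
Let $n\geq4$ and $\Bf\in\cF$. A field $\Bu\in\cU$ is a solution of \eqref{NS} if and only if
\begin{equation}\label{mild}
\Bu=\cS\Bf+\cB(\Bu,\Bu).
\end{equation}
In that case $\Bu=\cS(\Bf-\Bu\cdot\nabla\Bu)$, and $p=\mathcal R_i\mathcal R_j(u_iu_j)-\partial_i(-\Delta)^{-1}f_i$ is a pressure, where $\mathcal R_i$ are the Riesz transforms. For $n\geq5$,
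\begin{equation}\label{reg}
\nabla\Bu,\,p\in\cM^{2,2},\qquad\nabla^2\Bu,\,\nabla p\in\cM^{4/3,3}.
\end{equation}
If $n\geq4$, $\Bf\in L^{n/3,\infty}$, and $\Bu\in L^{n,\infty}$, then $\nabla\Bu,p\in L^{n/2,\infty}$ and $\nabla^2\Bu,\nabla p\in L^{n/3,\infty}$. In each case these norms are bounded in terms of the norms of $\Bu$ and $\Bf$.
\end{lemma}

\begin{proof}
The right side of \eqref{mild} lies in $\cU$ and solves the Stokes system with force $\Bf-\div(\Bu\otimes\Bu)$ and the stated pressure. A solution of the unforced Stokes system in $\cU$ is biharmonic and tempered, hence a polynomial. It vanishes because its mean square over $B_R$ tends to zero as $R\to\infty$. This proves the equivalence.

The bounds for $\nabla\Bu$ and $p$ follow from \eqref{mild} and (a). Thus $\Bu\cdot\nabla\Bu$ belongs to $\cM^{4/3,3}$ or $L^{n/3,\infty}$, respectively. The same uniqueness argument gives $\Bu=\cS(\Bf-\Bu\cdot\nabla\Bu)$, and (a) gives the remaining bounds.
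\end{proof}

In the rest of this section and in Section \ref{sec:high}, we assume that $n\geq5$, that $\Bu\in\cU$ is a solution, and that
\begin{equation}\label{divfree}
\div\Bf=0,\qquad p=\mathcal R_i\mathcal R_j(u_iu_j).
\end{equation}
This costs no generality, since the Leray projection is bounded on $\cF$. Let $\omega=\omega(\Bu)=(\partial_iu_j-\partial_ju_i)_{i<j}$ be the vorticity.

Since $\Bu\in L^4_\loc\cap H^1_\loc\cap W^{2,4/3}_\loc$, we may multiply \eqref{NS} by $\Bu$ to get
\begin{equation}\label{energy}
-\tfrac12\Delta|\Bu|^2+|\nabla\Bu|^2+\Bu\cdot\nabla H=\Bf\cdot\Bu.
\end{equation}
Adding $-\Delta p=\partial_iu_j\partial_ju_i$ yields
\begin{equation}\label{head}
-\Delta H+\Bu\cdot\nabla H=\Bf\cdot\Bu-|\omega|^2.
\end{equation}
Here $H\in\cM^{2,2}$, $\nabla H\in\cM^{4/3,3}$, and every term of \eqref{head} belongs to $\cM^{1,4}$. In particular, $K$ and $\cH$ in \eqref{defKH} are finite, and $[\Bf\cdot\Bu]_{1,4}\leq N[\Bu]_{4,1}$.

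\begin{lemma}[Local energy estimate]\label{lem:energy}
We have $[\Bu]_{4,1}^2\leq CK(K+K^2+N)$.
\end{lemma}

\begin{proof}
Let $D=[\nabla\Bu]_{2,2}<\infty$. By \eqref{divfree}, \eqref{Hedberg}, and (a),
\[
[H]_{2,2}\leq C[\Bu]_{4,1}^2\leq CKD.
\]
Testing \eqref{energy} with a cutoff adapted to an arbitrary ball gives
\[
D^2\leq C\big(K^2+K[H]_{2,2}+N[\Bu]_{4,1}\big)\leq C\big(K^2+K^2D+N^2+KD\big).
\]
Hence $D\leq C(K+K^2+N)$, and the claim follows.
\end{proof}

\subsection{Estimates for the total head pressure}
Gaussian bounds for divergence-free drifts are classical \cite{Osada}. We need their dependence on the size of the drift, so we include a proof by the method of Nash and Davies \cite{Davies,FS}.

\begin{lemma}\label{lem:green}
Let $2<s<4$ and $\Lambda\geq1$. Let $\Bb$ be smooth, divergence free, and bounded together with all its derivatives, and assume $[\Bb]_{s,1}\leq\Lambda$. For each nonnegative $\chi\in C_c^\infty(\R^n)$ there is a smooth function $\psi$ such that
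\[
-\Delta\psi-\Bb\cdot\nabla\psi=\chi,\qquad0\leq\psi\leq C\Lambda^{n-2}I_2\chi.
\]
\end{lemma}

\begin{proof}
Let $\Gamma(t,x,y)\geq0$ be the fundamental solution of $\partial_t-\Delta-\Bb\cdot\nabla$. Let $v$ be the solution with initial value $0\leq v_0\in C_c^\infty$. For each fixed $\Bb$ it has Gaussian decay, which justifies the integrations below. For $a\in\R^n$, the function $w=e^{a\cdot x}v$ solves
\[
\partial_tw=\Delta w+(\Bb-2a)\cdot\nabla w+(|a|^2-a\cdot\Bb)w.
\]
Multiply by $mw^{m-1}$, where $m\geq2$. The transport term integrates to zero, and \eqref{FP} gives $\int|\Bb|w^m\leq C\Lambda\|\nabla w^{m/2}\|_{L^2}\|w^{m/2}\|_{L^2}$. Therefore
\begin{equation}\label{Lm}
\frac d{dt}\int w^m\,dx+\int|\nabla w^{m/2}|^2\,dx\leq m^2\mu\int w^m\,dx,\qquad\mu:=C\Lambda^2|a|^2.
\end{equation}

Fix $t_0\geq0$ and put $z=(e^{-2m\mu(t-t_0)}w)^m$. By \eqref{Lm} with the exponents $m$ and $2m$, the norm $\|z\|_{L^1}$ is nonincreasing and $\frac d{dt}\|z\|_{L^2}^2+\|\nabla z\|_{L^2}^2\leq0$. Nash's inequality $\|z\|_{L^2}^{2+4/n}\leq C\|\nabla z\|_{L^2}^2\|z\|_{L^1}^{4/n}$ then yields
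\[
\|w(t_0+\tau)\|_{L^{2m}}\leq(C\tau^{-n/4})^{1/m}e^{2m\mu\tau}\|w(t_0)\|_{L^m}.
\]
Apply this successively with $m=2^k$ and $\tau=3\cdot4^{-k}t$ for $k=1,2,\ldots$. We obtain
\[
\|w(t)\|_{L^\infty}\leq Ct^{-n/4}e^{6\mu t}\|w(0)\|_{L^2}.
\]
The adjoint evolution, in which $(\Bb,a)$ is replaced by $(-\Bb,-a)$, satisfies the same bound. By duality and composition,
\[
e^{a\cdot(x-y)}\Gamma(t,x,y)\leq Ct^{-n/2}e^{C\Lambda^2|a|^2t}.
\]
Optimizing in $a$ gives $\Gamma\leq Ct^{-n/2}\exp(-|x-y|^2/(C\Lambda^2t))$. Consequently $\int_0^\infty\Gamma\,dt\leq C\Lambda^{n-2}|x-y|^{2-n}$, and $\psi(x)=\int_0^\infty\!\int\Gamma(t,x,y)\chi(y)\,dy\,dt$ has the required properties.
\end{proof}

Define
\[
\sigma:=\Big(\frac1q-\frac12\Big)_+,\qquad\beta:=\frac nq-3+(n-4)\sigma,\qquad\gamma:=1+2\sigma+\beta.
\]
The number $\gamma$ decreases with $q$ and equals $\frac43$ at $q=q_n$. Thus our choice of $q$ gives
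\begin{equation}\label{gamma}
1<\gamma<\tfrac43,\qquad0<\beta<\tfrac13.
\end{equation}

\begin{lemma}[Estimate for the total head pressure]\label{lem:head}
Let $2<s<4$ and $\Lambda\geq1$, and suppose that $[\Bu]_{s,1}\leq\Lambda$ and $[\Bu]_{4,1}\leq\Lambda^{3/2}$. Then $\cH\leq CN\Lambda^\gamma$.
\end{lemma}

\begin{proof}
By translation and scaling, it suffices to show that $\int H\chi\,dx\leq CN\Lambda^\gamma$ for all nonnegative $\chi\in C_c^\infty(B_1)$ with $\|\chi\|_{L^2}\leq1$.

{\it Step 1.} Let $\Bb$ be the mollification of $\Bu$ at scale $\varepsilon$. Mollification does not increase Morrey norms, so Lemma \ref{lem:green} applies. It gives $\psi$ with $0\leq\psi\leq C(\Lambda,\chi)(1+|x|)^{2-n}$, uniformly in $\varepsilon$. By \eqref{head},
\[
-\Delta H+\Bb\cdot\nabla H=\Bf\cdot\Bu-|\omega|^2+(\Bb-\Bu)\cdot\nabla H.
\]
Test this equation with $\psi\zeta_R$, where $\zeta_R$ is a standard cutoff for $B_R\subset B_{2R}$. Integrate by parts so that no derivative falls on $\psi$ in the terms containing derivatives of $\zeta_R$. These terms are then at most
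\[
C(\Lambda,\chi)R^{2-n}\int_{B_{2R}}\Big(\frac{|\nabla H|}R+\frac{|H|}{R^2}+\frac{|H||\Bb|}R\Big)dx=O(R^{-2}).
\]
Letting $R\to\infty$, we find
\begin{equation}\label{dual}
\int H\chi\,dx\leq\int\psi|\Bf||\Bu|\,dx+\int\psi|\Bb-\Bu||\nabla H|\,dx.
\end{equation}
The last integral tends to zero with $\varepsilon$. Indeed, $\Bb\to\Bu$ in $L^4_\loc$, and the contribution of $\{|x|>R\}$ is $O(R^{-2})$ uniformly in $\varepsilon$, because $|\Bb-\Bu||\nabla H|$ is bounded in $\cM^{1,4}$.

{\it Step 2.} For $t>0$ put $E_t=\{\psi>t\}$ and $\phi_t=\min\{(2\psi/t-1)_+,1\}$. The function $\phi_t$ is Lipschitz, has compact support, and equals one on $E_t$. When we test the equation for $\psi$ with $\phi_t$, the drift term vanishes. Hence
\begin{equation}\label{cap}
\int|\nabla\phi_t|^2\,dx=\frac2t\int\chi\phi_t\,dx\leq\frac Ct\min\{1,|E_{t/2}|^{1/2}\}.
\end{equation}
The number $L=\sup_{t>0}t^{2n/(n-4)}|E_t|$ is finite by the decay and boundedness of $\psi$. The Sobolev inequality and \eqref{cap} give $|E_t|^{(n-2)/n}\leq Ct^{-1}|E_{t/2}|^{1/2}$. Thus $L^{(n-2)/n}\leq CL^{1/2}$, and $L\leq C$ since $n>4$. Set
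\[
r=r(t):=\begin{cases}t^{-1/(n-2)},&t\leq1,\\ t^{-2/(n-4)},&t>1.\end{cases}
\]
Now \eqref{cap} gives $\int|\nabla\phi_t|^2\leq Cr^{n-2}$. By the Sobolev inequality and \eqref{FP},
\begin{equation}\label{level}
|E_t|\leq Cr^n,\qquad\|\Bu\|_{L^2(E_t)}\leq C\Lambda r^{(n-2)/2}.
\end{equation}
Moreover, Lemma \ref{lem:green} gives $\psi\leq C\Lambda^{n-2}|x|^{2-n}$ for $|x|\geq2$. Therefore $E_t\subset B_R$ with $R=C\Lambda\max\{r,1\}$, and
\begin{equation}\label{level2}
\|\Bf\|_{L^q(E_t)}\leq CNR^{n/q-3},\qquad\|\Bu\|_{L^4(E_t)}\leq C\Lambda^{3/2}R^{(n-4)/4}.
\end{equation}

{\it Step 3.} Let $q'$ be the conjugate exponent of $q$. We claim that
\[
\|\Bu\|_{L^{q'}(E_t)}\leq C\Lambda^{1+2\sigma}r^{n/q'-1}(R/r)^{(n-4)\sigma}.
\]
If $q\geq2$, then $\sigma=0$, and the claim follows from \eqref{level} and H\"older's inequality. If $q<2$, then $\frac1{q'}=\frac{1-4\sigma}2+\frac{4\sigma}4$, and we interpolate between the $L^2$ bound in \eqref{level} and the $L^4$ bound in \eqref{level2}. In both cases,
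\[
\int_{E_t}|\Bf||\Bu|\,dx\leq CN\Lambda^{1+2\sigma}r^{n-4}(R/r)^\beta\leq CN\Lambda^\gamma r^{n-4}\max\{1,r^{-\beta}\}.
\]
Integrating in $t$ and using \eqref{gamma}, we get
\[
\int\psi|\Bf||\Bu|\,dx\leq CN\Lambda^\gamma\Big(\int_0^1t^{-\frac{n-4}{n-2}}\,dt+\int_1^\infty t^{-2+\frac{2\beta}{n-4}}\,dt\Big)\leq CN\Lambda^\gamma.
\]
Insert this in \eqref{dual} and let $\varepsilon\to0$.
\end{proof}

\section{A priori estimates for the velocity}\label{sec:apriori}

The purpose of this section is to prove the following bound.

\begin{pro}\label{pro:apriori}
Let $n\geq4$ and $\|\Bf\|_\cF\leq N$. Every solution $\Bu\in\cU$ of \eqref{NS} satisfies $\|\Bu\|_\cU\leq C(N)$. If $\Bf=0$, then $\Bu=0$.
\end{pro}

\subsection{Dimensions five and higher}\label{sec:high}
Write $v^r=\Bv\cdot x/|x|$ for the radial component of a field $\Bv$. We use the annuli
\[
A_0=\{3<|x|<4\},\qquad A_1=\{2<|x|<5\},\qquad A_2=\{1<|x|<6\}.
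\]
Fix $\xi\in C_c^\infty(A_1)$ with $0\leq\xi\leq1$ and $\xi=1$ on $A_0$.

\begin{lemma}\label{lem:divcurl}
For each $\varepsilon>0$ there is $C_\varepsilon$ such that every divergence-free $\Bv\in H^1(A_1)$ satisfies
\[
\|\nabla(\xi\Bv)\|_{L^{4/3}}\leq\varepsilon\|\Bv\|_{L^2(A_1)}+C_\varepsilon\big(\|\omega(\Bv)\|_{L^{4/3}(A_1)}+\|v^r\|_{L^2(A_1)}\big).
\]
\end{lemma}

\begin{proof}
For any $\zeta\in C_c^\infty(A_1)$, the Calder\'on-Zygmund inequality applied to the divergence and curl of $\zeta\Bv$ gives
\begin{equation}\label{CZ}
\|\nabla(\zeta\Bv)\|_{L^{4/3}}\leq C(\zeta)\big(\|\omega(\Bv)\|_{L^{4/3}(A_1)}+\|\Bv\|_{L^{4/3}(\supp\zeta)}\big).
\end{equation}
If the lemma fails, there is a sequence $\Bv_k$, bounded in $L^2(A_1)$, with $\|\nabla(\xi\Bv_k)\|_{L^{4/3}}=1$, $\omega(\Bv_k)\to0$ in $L^{4/3}(A_1)$, and $v_k^r\to0$ in $L^2(A_1)$. By \eqref{CZ}, a subsequence converges in $L^{4/3}_\loc(A_1)$. Its limit $\Bv$ has zero divergence, zero vorticity, and zero radial component.

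Since $A_1$ is simply connected, $\Bv$ is the gradient of a harmonic function independent of $|x|$. Such a function is harmonic on $S^{n-1}$, hence constant. So $\Bv=0$, and \eqref{CZ} gives $\|\nabla(\xi\Bv_k)\|_{L^{4/3}}\to0$, a contradiction.
\end{proof}

\begin{lemma}[Morrey control from an extremal ball]\label{lem:extremal}
Let $\eta>0$ satisfy $\eta\geq\cH$ and $\eta^{3/2}\geq N[\Bu]_{4,1}$. Then
\[
K\leq C(\eta^{1/2}+\eta^{3/4}).
\]
\end{lemma}

\begin{proof}
{\it Step 1.} Define
\[
P(y,\rho):=-\rho^{2-n}\int_{B_\rho(y)}(np+|\Bu|^2)\,dx=\rho^{2-n}\int_{B_\rho(y)}\Big(\frac{n-2}2|\Bu|^2-nH\Big)dx.
\]
By \eqref{reg}, $P_*:=\sup_{y,\rho}P(y,\rho)$ is finite. The second expression shows that
\begin{equation}\label{Plower}
K^2\leq C(P_*+C\eta).
\end{equation}
Choose a ball on which $P\geq P_*-\eta$. All quantities in the lemma, and $P_*$, are invariant under translations and under \eqref{scaling}. We may therefore assume that this ball is $B_1(0)$. Write $P(\rho)=P(0,\rho)$.

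Test $-\Delta p=\partial_i\partial_j(u_iu_j)$ with a radial function whose gradient is $a(|x|)x$, where $a$ is smooth, compactly supported, and constant near zero. This gives
\[
\int a(|x|)(np+|\Bu|^2)+|x|a'(|x|)\big(p+(u^r)^2\big)\,dx=0.
\]
Letting $a$ tend to the indicator function of $[0,\rho]$, we obtain for almost every $\rho$
\begin{equation}\label{Psphere}
P(\rho)=-\rho^{3-n}\int_{\partial B_\rho}\big(p+(u^r)^2\big)=\rho^{3-n}\int_{\partial B_\rho}\Big(\frac{|\Bu|^2}2-H-(u^r)^2\Big).
\end{equation}
The function $P$ is locally absolutely continuous. Differentiating its definition and using \eqref{Psphere}, we find
\begin{equation}\label{monotone}
P'(\rho)=\rho^{2-n}\int_{\partial B_\rho}\big((n-2)(u^r)^2+2H_--2H_+\big).
\end{equation}

By the choice of the ball, $P(6)-P(1)\leq\eta$. Also $\|H_+\|_{L^2(B_6)}\leq C\eta$. Thus \eqref{monotone} yields
\begin{equation}\label{small}
\int_{A_2}\big((u^r)^2+H_-\big)\,dx\leq C\eta,
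\end{equation}
and $P(\rho)\geq P_*-C\eta$ for $1\leq\rho\leq6$. Integrating \eqref{Psphere} over $3<\rho<4$ and using \eqref{Plower} and \eqref{small}, we conclude that
\begin{equation}\label{Kannulus}
K^2\leq C\int_{A_0}|\Bu|^2\,dx+C\eta.
\end{equation}

{\it Step 2.} Let $\Phi$ be the convex Lipschitz function with
\[
\Phi(0)=0,\qquad\Phi'(t)=(\eta+t_-)^{-1/2}.
\]
Then $|\Phi(t)|\leq\eta^{-1/2}t_++2t_-^{1/2}$. By \eqref{small} and the bound on $H_+$,
\begin{equation}\label{Phi}
\|\Phi(H)\|_{L^2(A_2)}\leq C\eta^{1/2}.
\end{equation}
Since $\Delta H\in L^1_\loc$ and $\Phi'$ is bounded and continuous, mollification gives Kato's inequality $\Delta\Phi(H)\geq\Phi'(H)\Delta H$ in distributions. Since $\Bu\in L^4_\loc$ and $H\in W^{1,4/3}_\loc$, we also have $\Phi'(H)\Bu\cdot\nabla H=\div(\Phi(H)\Bu)$. Hence \eqref{head} implies
\[
\Phi'(H)|\omega|^2\leq\Delta\Phi(H)-\div(\Phi(H)\Bu)+\Phi'(H)\Bf\cdot\Bu.
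\]
Test with a nonnegative \emph{radial} function in $C_c^\infty(A_2)$ that equals one on $A_1$. Only $u^r$ appears in the transport term. By \eqref{small}, \eqref{Phi}, and the assumption on $\eta$,
\begin{align*}
\int_{A_1}\frac{|\omega|^2}{(\eta+H_-)^{1/2}}\,dx
&\leq C\|\Phi(H)\|_{L^2(A_2)}\big(1+\|u^r\|_{L^2(A_2)}\big)+C\eta^{-1/2}N[\Bu]_{4,1}\\
&\leq C(\eta^{1/2}+\eta).
\end{align*}
H\"older's inequality and \eqref{small} now give
\begin{equation}\label{vort}
\begin{aligned}
\|\omega\|_{L^{4/3}(A_1)}&\leq\Big(\int_{A_1}\frac{|\omega|^2}{(\eta+H_-)^{1/2}}\,dx\Big)^{1/2}\Big(\int_{A_1}(\eta+H_-)\,dx\Big)^{1/4}\\
&\leq C(\eta^{1/2}+\eta^{3/4}).
\end{aligned}
\end{equation}

{\it Step 3.} Apply the first inequality in \eqref{Hedberg} to $\xi\Bu$, noting that $[\xi\Bu]_{2,1}\leq K$. The boundedness of $\HL$ on $L^{4/3}$, Lemma \ref{lem:divcurl}, \eqref{small}, and \eqref{vort} yield
\[
\int_{A_0}|\Bu|^2\,dx\leq CK\|\nabla(\xi\Bu)\|_{L^{4/3}}\leq C\varepsilon K^2+C_\varepsilon K(\eta^{1/2}+\eta^{3/4}).
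\]
Substitute this in \eqref{Kannulus} and take $\varepsilon$ small, depending only on $n$. Young's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:apriori} for $n\geq5$]
By \eqref{gamma}, we can fix $s\in(2,4)$ so close to $2$ that
\[
\theta:=\Big(2-\frac2s\Big)\gamma\in\Big(1,\frac43\Big).
\]
By Lemma \ref{lem:energy} it is enough to bound $K$, and we may assume $K\geq1+N$. That lemma then gives $[\Bu]_{4,1}\leq CK^{3/2}$, and interpolation gives $[\Bu]_{s,1}\leq CK^{2-2/s}$. Lemma \ref{lem:head} with $\Lambda=CK^{2-2/s}$ yields $\cH\leq CNK^\theta$.

Consequently $\eta=C(1+N)K^\theta\geq1$ is admissible in Lemma \ref{lem:extremal}, and
\[
K\leq C(1+N)^{3/4}K^{3\theta/4}.
\]
Since $3\theta/4<1$, we obtain $K\leq C(1+N)^{3/(4-3\theta)}$.

If $\Bf=0$, Lemma \ref{lem:head} with $N=0$ and any large $\Lambda$ gives $\cH=0$. Every $\eta>0$ is then admissible in Lemma \ref{lem:extremal}, so $K=0$.
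\end{proof}

\subsection{Dimension four}
Here $\Bf\cdot\Bu$ need not be locally integrable, so we localize the energy in frequency instead of space. Take a smooth, radial, radially nonincreasing function $\varphi$ on $\R^4$ that equals one on $B_1$ and vanishes outside $B_2$. Let $S_j$ be the Fourier multiplier with symbol $\varphi(2^{-j}\,\cdot)$, and put $\Delta_j=S_j-S_{j-1}$. The symbol of $\Delta_j$ takes values in $[0,1]$.

\begin{proof}[Proof of Proposition \ref{pro:apriori} for $n=4$]
{\it Step 1.} By Lemma \ref{lem:rep}, $\Bu$ is the Stokes potential of a field in $L^{4/3,\infty}$. Young's inequality shows that $\Delta_j\Bu$ and all its derivatives belong to $L^s$ for every $s>\frac43$, and that
\[
d_j:=2^j\|\Delta_j\Bu\|_{L^2}\quad\text{satisfies}\quad d:=\sup_{j\in\mathbb Z}d_j<\infty.
\]
Since $\Bu\in L^{4,\infty}$, the fields $S_j\Bu$ and $\nabla S_j\Bu$ tend to zero uniformly as $j\to-\infty$. Let $\delta_j=\sum_k2^{-|k-j|}d_k\leq3d$. Summing Bernstein's inequalities, we get
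\[
\|S_j\Bu\|_{L^\infty}+\|\nabla S_j\Bu\|_{L^{4,2}}\leq C2^j\delta_j,\qquad\|\Bu-S_j\Bu\|_{L^2}\leq C2^{-j}\delta_j.
\]
If $d>0$, it follows that $|\{|\Bu|>C2^jd\}|\leq C2^{-4j}$ for all $j$; if $d=0$, then $\Bu=0$. Hence $\|\Bu\|_{L^{4,\infty}}\leq Cd$.

Write $T(\Bv,\Bw)=\int(\Bu\cdot\nabla\Bv)\cdot\Bw\,dx$, and define the flux
\[
\Pi_j:=T(S_j\Bu,\Bu-S_j\Bu).
\]
H\"older's inequality for $L^{4,\infty}\times L^{4,2}\times L^2$ gives
\begin{equation}\label{flux}
|\Pi_j|\leq Cd\,\delta_j^2.
\end{equation}
In particular, $\Pi_*:=\sup_j|\Pi_j|$ is finite.

{\it Step 2.} Let $\Bv=S_{j-1}\Bu$, $\Bz=\Delta_j\Bu$, and $\Bw=\Bu-S_j\Bu$. Both $\Bz$ and $\nabla\Bz$ lie in $L^{2,1}\cap L^{4,1}$. This allows us to test \eqref{NS} with $\Bz$, and it justifies the identities $T(\Bz,\Bz)=0$, $T(\Bz,\Bv)=-T(\Bv,\Bz)$, and $T(\Bz,\Bu)=-T(\Bu,\Bz)$. Thus
\[
\Pi_j-\Pi_{j-1}=T(\Bz,\Bw)-T(\Bv,\Bz)=T(\Bz,\Bu)=\int\nabla\Bu:\nabla\Bz\,dx-\int\Bf\cdot\Bz\,dx.
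\]
The symbol of $\Delta_j$ dominates its square, so the first integral is at least $\|\nabla\Bz\|_{L^2}^2\geq d_j^2/4$. The second is at most $CN\|\Bz\|_{L^{4,1}}\leq CNd_j$ in absolute value. Therefore
\begin{equation}\label{increment}
\Pi_j-\Pi_{j-1}\geq\tfrac18d_j^2-CN^2,
\end{equation}
and in particular $d^2\leq C(\Pi_*+N^2)$.

{\it Step 3.} Let $\eta>0$, let $m\geq1$ be an integer, and put $Y=\eta+mN^2$. Choose $J$ with $|\Pi_J|\geq\Pi_*-\eta$. Set $j=J+m$ if $\Pi_J\geq0$, and $j=J-m$ otherwise.

In either case $\Pi_{j+m}-\Pi_{j-m}\leq\eta$. Summing \eqref{increment} between $j-m$ and $j+m$, and then between $J$ and $j$, we obtain
\[
\sum_{|k-j|<m}d_k^2\leq CY,\qquad|\Pi_j|\geq\Pi_*-CY.
\]
The first bound gives $\delta_j\leq CY^{1/2}+C2^{-m}d$. By the second bound and \eqref{flux},
\[
\Pi_*\leq C(1+d)Y+C4^{-m}d^3.
\]
Letting $\eta\to0$, we arrive at
\[
d^2\leq C(1+d)mN^2+C4^{-m}d^3.
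\]
Choose the least $m\geq1$ for which $C4^{-m}d\leq\frac12$. Then $d^2\leq CN^2(1+d)\log(2+d)$. This bounds $d$ in terms of $N$, and gives $d=0$ when $N=0$.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:morrey}}\label{sec:proof}

We begin with a compactness statement, and use it to turn Proposition \ref{pro:apriori} into a pointwise bound.

\begin{lemma}\label{lem:compact}
Let $\Bf_k$ be bounded in $\cF$ and converge to $\Bf$ in $L^1_\loc$. Let $\Bu_k\in\cU$ solve \eqref{NS} with force $\Bf_k$. Then a subsequence of $\Bu_k$ converges in $L^2_\loc$ to a solution $\Bu\in\cU$ with force $\Bf$.
\end{lemma}

\begin{proof}
By Proposition \ref{pro:apriori} and Lemma \ref{lem:rep}, the sequence $\Bu_k$ is bounded in $\cU$, in $L^3_\loc$, and in $W^{1,3/2}_\loc$. A subsequence therefore converges in $L^2_\loc$ and almost everywhere. The limit belongs to $\cU$ by Fatou's lemma, and the weak formulation passes to the limit.
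\end{proof}

\begin{pro}[Pointwise estimate]\label{pro:pointwise}
Let $n\geq4$ and $\|\Bf\|_\cF\leq N$. Every solution $\Bu\in\cU$ satisfies $|\Bu|\leq C(N)(\HL\Bf)^{1/3}$ almost everywhere.
\end{pro}

\begin{proof}
We may assume $\Bf\neq0$. Then $W:=(\HL\Bf)^{1/3}$ is positive and finite almost everywhere.

{\it Step 1.} For each $\varepsilon>0$ there is $\delta=\delta(N,\varepsilon)>0$ such that
\begin{equation}\label{smallness}
\rho W(x)\leq\delta\quad\Longrightarrow\quad\fint_{B_\rho(x)}|\Bu|^2\leq\frac{\varepsilon^2}{\rho^2}.
\end{equation}
Otherwise, after translation and scaling, there are forces with $\|\Bf_k\|_\cF\leq N$ and $\HL\Bf_k(0)\to0$, and solutions $\Bu_k\in\cU$ with $\fint_{B_1}|\Bu_k|^2>\varepsilon^2$. Then $\Bf_k\to0$ in $L^1_\loc$. Lemma \ref{lem:compact} produces a nonzero unforced solution in $\cU$, contrary to Proposition \ref{pro:apriori}.

{\it Step 2.} Put $\HL_2g=(\HL|g|^2)^{1/2}$ and $\rho_*=\delta/W(x)$. Using \eqref{smallness} for $\rho\leq\rho_*$ and Proposition \ref{pro:apriori} for $\rho>\rho_*$, we find
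\begin{align*}
I_1(|\Bu|^2)(x)&=C\int_0^\infty\fint_{B_\rho(x)}|\Bu|^2\,dy\,d\rho\\
&\leq C\int_0^{\rho_*}\min\Big\{\frac{\varepsilon^2}{\rho^2},(\HL_2\Bu(x))^2\Big\}\,d\rho+\frac{C[\Bu]_{2,1}^2}{\rho_*}\\
&\leq C\varepsilon\,\HL_2\Bu(x)+C(N,\varepsilon)W(x).
\end{align*}
Together with \eqref{mild}, \eqref{kernel}, and the second inequality in \eqref{Hedberg}, this gives
\begin{equation}\label{iterate}
|\Bu|\leq C_1W+C_0\varepsilon\,\HL_2\Bu,
\end{equation}
where $C_1=C_1(N,\varepsilon)$ and $C_0$ depends only on $n$.

{\it Step 3.} The operator $\HL_2$ is monotone and sublinear. By (a) and \eqref{CR}, there is $C_2=C_2(n)$ such that $\|\HL_2g\|_\cU\leq C_2\|g\|_\cU$ and $\HL_2W\leq C_2W$. Take $\varepsilon=(2C_0C_2)^{-1}$. Iterating \eqref{iterate} $k$ times gives
\[
|\Bu|\leq2C_1W+(C_0\varepsilon)^k\HL_2^k\Bu.
\]
The last term has norm at most $2^{-k}\|\Bu\|_\cU$ in $\cU$, so it tends to zero almost everywhere along a subsequence. This proves the proposition.
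\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:morrey}]
{\it Step 1. Estimates and regularity.} Proposition \ref{pro:pointwise} gives \eqref{pointwise} for every solution in $\cU$. If $\Bf\in L^{n/3,\infty}$, then $\HL\Bf\in L^{n/3,\infty}$, so every solution in $\cU$ lies in $L^{n,\infty}$. Lemma \ref{lem:rep} then gives \eqref{norms}. The last assertion of (ii) follows from $\HL(|x|^{-3})\leq C|x|^{-3}$, which holds for $n\geq4$.

If $\Bf$ is locally bounded on an open set, then so is $\HL\Bf$, because $[\Bf]_{1,3}<\infty$. By \eqref{pointwise}, so is $\Bu$. The interior $L^s$ and Schauder estimates for the Stokes system \cite[Chapter IV]{Galdi} now give (iii).

{\it Step 2. Uniqueness.} For $N\leq1$, \eqref{pointwise} and (a) show that every solution in $\cU$ satisfies $\|\Bu\|_\cU\leq CN^{1/3}$. If $\Bu$ and $\Bv$ are two solutions, \eqref{mild} gives
\[
\|\Bu-\Bv\|_\cU\leq CN^{1/3}\|\Bu-\Bv\|_\cU.
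\]
Thus $\Bu=\Bv$ when $N$ is small, which proves (iv).

{\it Step 3. Existence for truncated forces.} Suppose that $\Bf$ is invariant under the dilations \eqref{scaling} in a group $G$, where $G$ is $\{1\}$, $\{\lambda^j:j\in\mathbb Z\}$, or $(0,\infty)$. For $k\geq1$ define
\begin{align*}
\Bf_k&=\Bf\,\mathbf 1_{\{|\Bf|\leq k,\ |x|\leq k\}},&w&=(1+|x|)^{-n/3},&\Omega&=\R^n&&\text{if }G=\{1\},\\
\Bf_k&=\Bf\,\mathbf 1_{\{|x|^3|\Bf|\leq k\}},&w&=|x|^{-1},&\Omega&=\R^n\setminus\{0\}&&\text{otherwise.}
\end{align*}
In both cases $\Bf_k$ is $G$-invariant, $|\Bf_k|\leq|\Bf|$, and $\HL\Bf_k\leq C_kw^3$.

Let $X\subset L^{n,\infty}$ be the Banach space of continuous $G$-invariant fields on $\Omega$ with finite norm $\sup|\Bv|/w$. By \eqref{kernel} and \eqref{Hedberg}, $\cS\Bf_k\in X$. For $\Bv$ in a bounded subset of $X$, the fields $\cB(\Bv,\Bv)$ are $G$-invariant, locally equicontinuous on $\Omega$, and bounded by $CI_1(w^2)$.

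If $G\neq\{1\}$, then $I_1(w^2)=Cw$, and the norm of $X$ is determined on a compact annulus. If $G=\{1\}$, then $I_1(w^2)\leq C(1+|x|)^{1-2n/3}$, which is $o(w)$ at infinity because $n>3$. In either case, the Arzel\`a-Ascoli theorem shows that the continuous map $\Bv\mapsto\cB(\Bv,\Bv)$ is compact on $X$.

Consider the equation
\[
\Bv=\tau_1\cB(\Bv,\Bv)+\tau_2\,\cS\Bf_k\quad\text{in }X,
\]
as $(\tau_1,\tau_2)$ moves along straight segments from $(0,0)$ to $(1,0)$ and then to $(1,1)$. On the first segment, $\tau_1\Bv$ is an unforced solution. Proposition \ref{pro:apriori} gives $\tau_1\Bv=0$, and hence $\Bv=0$. On the second segment, $\Bv$ solves \eqref{NS} with force $\tau_2\Bf_k$, and Proposition \ref{pro:pointwise} gives $\|\Bv\|_X\leq C(N)C_k^{1/3}$. The Leray-Schauder degree on a large ball of $X$ is therefore equal to one along the whole path. At $(1,1)$ we obtain a solution $\Bu_k\in X$ with force $\Bf_k$.

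{\it Step 4. Passage to the limit.} We have $\|\Bf_k\|_\cF\leq\|\Bf\|_\cF$ and $\Bf_k\to\Bf$ in $L^1_\loc$. By Lemma \ref{lem:compact}, a subsequence of $\Bu_k$ converges in $L^2_\loc$ to a solution $\Bu\in\cU$ with force $\Bf$, and this limit is $G$-invariant. By Step 1, it belongs to $L^{n,\infty}$ when $\Bf\in L^{n/3,\infty}$. This proves (i) and completes the proof of both theorems.
\end{proof}

\end{document}
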